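\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}

\title[Kan--Thurston for finite groups]{A Kan--Thurston theorem for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that every connected space with finite homotopy groups agrees, through any prescribed dimension, with a plus construction of the classifying space of a finite group. In particular, for every $n$ there are non-trivial finite groups with no integral homology in degrees $1,\dots,n$. At a single prime, solvable groups already realize all simply connected examples.
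\end{abstract}

\maketitle

\section{Introduction}

This paper determines which homotopy types appear, in any finite range of dimensions, when the plus construction or a $p$-completion is applied to the classifying space of a finite group. The question underlies the study of other idempotent functors on these spaces. The $B\Z/p$-nullification and the $B\Z/p$-cellularization of $BG$ are assembled from completed classifying spaces \cite{Flores07a,Flores07}. Flores' counterexample to the idempotency of composites of localizations and cellularizations \cite{Flores09} comes from the first non-trivial Postnikov section of $B\Gamma^{\wedge}_2$, where $\Gamma=(\Z/2)^3\rtimes\Z/7$. Many such completions have been analyzed \cite{Levi95,CohenLevi}, but to our knowledge it was not known which Postnikov sections can occur.

For arbitrary discrete groups the answer is the theorem of Kan and Thurston \cite{KT}: every connected space is a plus construction of some $BG$. Its proofs and refinements \cite{BDH,Maunder,Leary} glue infinite acyclic groups together. No non-trivial finite group is acyclic \cite{Swan}, and it has been asked whether there is an $n$ such that every finite group with $H_i(G;\Z)=0$ for $1\leq i\leq n$ is trivial; see \cite{Adem}. Milgram \cite{Milgram} showed that the Mathieu group $M_{23}$ satisfies this vanishing condition for $n=4$, which disproved a conjecture of Giffen. We know of no earlier example with $n\geq5$.

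A space is \emph{$\pi$-finite} if it is connected, its homotopy groups are finite, and almost all of them are trivial. A space is \emph{$n$-acyclic} if its reduced integral homology vanishes in degrees $\leq n$. We use the same word for a group if its classifying space is $n$-acyclic, and for a map if its homotopy fibre is. Our results are collected in the following statement; they are proved as Theorems \ref{main} and \ref{quotient}, Proposition \ref{solvable}, and Corollaries \ref{sections} and \ref{locfin}.

\begin{theorem}\label{summary}
Let $n\geq1$, and let $X$ be a $\pi$-finite space.
\begin{enumerate}
\item There are a finite group $G$ and an $n$-acyclic map $BG\ra X$. Hence $X$ and a plus construction of $BG$ have the same $n$-th Postnikov section.
\item Every finite group is a subgroup of an $n$-acyclic finite group. Every finite perfect group is a quotient of one.
\item If $X$ is simply connected and its homotopy groups are $p$-groups, then $X$ has the same $n$-th Postnikov section as $B(P\rtimes T)^{\wedge}_p$, for a finite $p$-group $P$ and a finite abelian group $T$ of order prime to $p$.
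\item $X$ is homotopy equivalent to a plus construction of the classifying space of a countable locally finite group.
\end{enumerate}
\end{theorem}

Part (2) answers the question above in the negative. Part (1) shows more: the groups $H_2(G;\Z),\dots,H_n(G;\Z)$ of a finite perfect group can be arbitrary finite abelian groups. Part (1) is also best possible. Plus constructions of finite groups have finite homotopy groups, so the finiteness hypothesis is needed. Moreover, if $G$ is a non-trivial finite perfect group, then $BG^+$ has infinitely many non-trivial homotopy groups \cite[1.1.4]{Levi95}, so one cannot take $n=\infty$.

Section 2 contains background and a procedure that exchanges a higher homotopy group for a larger fundamental group. In Section 3 we construct the finite groups that make this exchange invisible to mod $p$ homology. Section 4 deals with all primes at once and produces $n$-acyclic finite groups, and Section 5 completes the proof of the theorem.

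\section{Preliminaries}

Spaces have the homotopy type of CW-complexes, and fibres and pullbacks are homotopy fibres and homotopy pullbacks. We write $\widetilde{E}$ for the universal cover of $E$, $P_nE$ for its $n$-th Postnikov section, and $E^{\wedge}_p$ for its Bousfield--Kan completion. If $G$ is finite and $H_1(G;\F_p)=0$, then $BG^{\wedge}_p$ is simply connected, its homotopy groups are finite $p$-groups, and $BG\ra BG^{\wedge}_p$ is a mod $p$ homology equivalence \cite[VII.3--4]{BK}.

The expression \emph{$n$-acyclic mod $p$} is defined like $n$-acyclic, with coefficients in $\F_p$. The following consequences of the Serre spectral sequence hold both integrally and mod $p$, and will be used freely.
\begin{itemize}
\item An $n$-acyclic map induces on homology, with any local coefficients, an isomorphism in degrees $\leq n$ and an epimorphism in degree $n+1$. (In the mod $p$ version the coefficients are $\F_p$-vector spaces.)
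\item If the target is simply connected, this conclusion for trivial coefficients implies that the map is $n$-acyclic.
\item Composites of $n$-acyclic maps are $n$-acyclic, and so are finite products of $n$-acyclic groups.
\end{itemize}
A connected space with finite homotopy groups has finite reduced homology groups. It is therefore $n$-acyclic if it is $n$-acyclic mod $p$ for every $p$.

\begin{lemma}\label{vanishing}
Let $E$ be a connected space with fundamental group $G$, and let $D$ be a normal subgroup of $G$ that acts trivially on $H_*(\widetilde{E};\F_p)$. If $\mathcal{H}$ is an $\F_pG$-module with $H_a(D;\mathcal{H})=0$ for $a<n$, then $H_a(E;\mathcal{H})=0$ for $a<n$.
\end{lemma}

\begin{proof}
Put $W=H_c(\widetilde{E};\F_p)$. For $a<n$ we have $H_a(D;W\otimes\mathcal{H})=W\otimes H_a(D;\mathcal{H})=0$. The Lyndon--Hochschild--Serre spectral sequence gives $H_a(G;W\otimes\mathcal{H})=0$ for $a<n$. As $c$ varies, these groups form the $E^2$-term of the spectral sequence of the universal covering, which converges to $H_*(E;\mathcal{H})$.
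\end{proof}

We also need the polynomial functors of Eilenberg and Mac Lane \cite{EM}. Let $\Lambda=\Z/p^e$, and let $\Psi$ be a functor from finite $\Lambda$-modules to $\F_p$-vector spaces. It is \emph{reduced} if $\Psi(0)=0$. It has \emph{degree $\leq n$} if, for all $M$ and $M'$, the linear map
$$
\F_p[\Hom(M,M')]\longrightarrow\Hom(\Psi(M),\Psi(M')),\qquad [f]\longmapsto\Psi(f),
$$
vanishes on the $(n+1)$-st power of the augmentation ideal. Here the source is the group algebra of the additive group $\Hom(M,M')$.

Suppose that $\Psi$ is reduced of degree $\leq n$ and that $J$ is a finite $\Lambda D$-module. Then $M\mapsto H_b(D;\Psi(M\otimes J))$ is again reduced of degree $\leq n$, because $f\mapsto f\otimes1$ is additive and $H_b(D;-)$ is linear.

\begin{lemma}\label{degree}
For $b,m\geq1$, the functor $\Psi(M)=H_b(K(M,m);\F_p)$ is reduced of degree $\leq b$.
\end{lemma}

\begin{proof}
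It is clearly reduced. The relevant power of the augmentation ideal is spanned by the elements $[f_0]\prod_{i=1}^{b+1}([f_i]-[0])$. Let $\varepsilon_i$ be the endomorphism of $M^{b+2}$ that annihilates the $i$-th factor and fixes the others, where $0\leq i\leq b+1$. The image of our element is the composite of three maps: $\Psi$ of the diagonal, the operator $\prod_{i=1}^{b+1}(1-\Psi(\varepsilon_i))$, and $\Psi$ of $(f_0,\dots,f_{b+1}):M^{b+2}\ra M'$. By the K\"unneth formula, the middle operator projects onto the degree $b$ part of $H_*\otimes\widetilde{H}_*^{\otimes(b+1)}$, where $H_*=H_*(K(M,m);\F_p)$. That part is zero.
\end{proof}

The next lemma is a geometric form of dimension shifting.

\begin{lemma}\label{descent}
Let $E$ be a connected space with fundamental group $G$. Let $m\geq2$, assume that $\pi_iE=0$ for $1<i<m$, and put $A=\pi_mE$. Suppose given
\begin{itemize}
\item an inclusion of $G$-modules $A\subset I_0$ with $H^{m+1}(G;I_0)=0$,
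\item an epimorphism $G'\ra G$, and
\item an inclusion of $G'$-modules $I_0\subset I$.
\end{itemize}
Let $E'$ be the pullback of $E\ra BG\leftarrow BG'$. Then there is a fibre sequence
$$
K(I,m-1)\longrightarrow E''\longrightarrow E',
$$
in which $\pi_1E'=G'$ acts on the homology of the fibre through its action on $I$, with the following properties.
\begin{enumerate}
\item $\pi_mE''=0$, and $\pi_iE''\ra\pi_iE$ is an isomorphism for $i>m$.
\item If $m>2$, then $\pi_1E''=G'$, $\pi_{m-1}E''=I/A$ as a $G'$-module, and $\pi_iE''=0$ for $1<i<m-1$. If $m=2$, then $\pi_1E''$ is an extension of $G'$ by the $G'$-module $I/A$.
\item A map $BH\ra E'$ lifts to $E''$ whenever $H^m(H;I_0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectral sequence of the universal covering yields an exact sequence
$$
H^m(E;I_0)\longrightarrow\Hom_G(A,I_0)\longrightarrow H^{m+1}(G;I_0)=0.
$$
Choose $w\in H^m(E;I_0)$ mapping to the inclusion. Its image in $H^m(E';I)$ is represented by a map $E'\ra K(I,m)_{hG'}$ over $BG'$. Define $E''$ as the pullback along this map of the zero section $BG'\ra K(I,m)_{hG'}$.

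The spaces $E'$ and $E$ have the same universal cover, and the boundary map $\pi_mE'\ra\pi_{m-1}K(I,m-1)$ is, up to sign, the inclusion $A\subset I$. So (1) and (2) follow from the homotopy exact sequence. The obstruction in (3) is the image in $H^m(H;I)$ of the pullback of $w$, and this pullback lies in $H^m(H;I_0)$.
\end{proof}

We call the passage from $E$ to $E''$ a \emph{descent step}. If we always apply it to the first non-trivial higher homotopy group, then at most $m-1$ steps remove $\pi_m$ without altering the groups above it. Thus at most $s(s-1)/2$ steps remove $\pi_2,\dots,\pi_s$. In particular, finitely many steps with $G'$ and $I$ finite turn a $\pi$-finite space into the classifying space of a finite group.

The difficulty is to choose $G'$ and $I$ so that the homology does not change in degrees $\leq n$. At a prime $p$ we do this with affine groups involving $\F_q^{\times}$, where $q$ is a power of $p$. These groups have homology at other primes, whose removal requires further affine groups. Section 4 explains how to make this process close up.

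\section{Cones in finite groups}

Baumslag, Dyer and Heller \cite{BDH} embed any abelian group in the centre of an acyclic group. We need a finite and functorial substitute for such embeddings. Fix $n\geq1$, a prime $p$, and $\Lambda=\Z/p^e$. Tensor products of modules are taken over $\Lambda$.

An \emph{$n$-cone} over $\Lambda$ is a pair $(D,J)$ consisting of a finite group $D$ and a finite $\Lambda D$-module $J$, together with a $D$-invariant element that generates a $\Lambda$-direct summand of $J$ isomorphic to $\Lambda$. We require that the coinvariants
$$
\Psi(M\otimes J)_D
$$
vanish for every finite $\Lambda$-module $M$ and every reduced functor $\Psi$ of degree $\leq n$. Here $D$ acts trivially on $M$. The invariant element gives a natural embedding $M\subset M\otimes J$.

Let $q=q(p,n)=p^k$, where $k$ is the least integer with $k(p-1)>n$. Let $R$ be the Galois ring $W(\F_q)/p^e$. It is a free $\Lambda$-module, and $R/p=\F_q$. We identify $C=\F_q^{\times}$ with the Teichm\"uller subgroup of $R^{\times}$. The group $C$ has order prime to $p$ and does not depend on $e$.

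The following lemma is a variant of the weight argument of Quillen \cite{Quillen}. Related vanishing arguments are due to Nesterenko and Suslin \cite{NS} and to Betley \cite{Betley}.

\begin{lemma}\label{scalars}
Let $W$ be a finite $\Lambda$-module and $V$ a finite $R$-module. Let $C$ act on $W\oplus V$ trivially on $W$ and by scalars on $V$. If $\Psi$ has degree $\leq n$ and $x\in\Psi(W\oplus V)$, then $x$ and $\Psi(1\oplus0)x$ have the same class in $\Psi(W\oplus V)_C$.
\end{lemma}

\begin{proof}
Let $\mathfrak{a}$ be the augmentation ideal of the group algebra $\F_p[R]$ of the additive group of $R$. The $C$-module $\mathfrak{a}^j/\mathfrak{a}^{j+1}$ is a quotient of the $j$-th tensor power over $\F_p$ of $\mathfrak{a}/\mathfrak{a}^2=\F_q$. After extending scalars to $\F_q$, this tensor power is a sum of characters
$$
t\longmapsto t^{\,p^{a_1}+\dots+p^{a_j}},\qquad 0\leq a_i<k.
$$

None of these characters is trivial when $1\leq j\leq n$. To see this, repeatedly replace $p$ equal summands $p^a$ by a single summand $p^{a+1}$, reading exponents modulo $k$. The sum does not change modulo $q-1$. We end with a non-empty sum of fewer than $k(p-1)$ terms in which each power occurs at most $p-1$ times. Such a sum lies strictly between $0$ and $q-1$.

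Consequently $\mathfrak{a}/\mathfrak{a}^{n+1}$ has no non-zero $C$-invariants, and the invariant element $\sum_{t\in C}([t]-[0])$ belongs to $\mathfrak{a}^{n+1}$. The map $t\mapsto1\oplus t$ from $R$ to the endomorphisms of $W\oplus V$ is an additive map followed by a translation. Since $\Psi$ has degree $\leq n$, we get
$$
\sum_{t\in C}\bigl(\Psi(1\oplus t)-\Psi(1\oplus0)\bigr)=0.
$$
Evaluating at $x$ and passing to coinvariants gives $(q-1)(x-\Psi(1\oplus0)x)=0$, and $q-1$ is invertible in $\F_p$.
\end{proof}

Let $V$ be a non-zero free $R$-module of finite rank. Put
$$
U(V)=\Hom_{\Lambda}(V,\Lambda),\qquad J(V)=\Lambda\oplus V,
$$
and let $u\in U(V)$ act on $J(V)$ by $u\cdot(c,v)=(c+u(v),v)$. If a group $G$ acts $R$-linearly on $V$, then $J(V)$ is a module over $U(V)\rtimes G$, and the element $(1,0)$ is invariant. In particular this applies to the scalar action of $C$.

\begin{lemma}\label{cone}
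The pair $(U(V)\rtimes C,J(V))$ is an $n$-cone. Moreover $H_b(U(V);\F_p)_C=0$ for $1\leq b\leq n$, so $U(V)\rtimes C$ is $n$-acyclic mod $p$.
\end{lemma}

\begin{proof}
Let $\Psi$ be reduced of degree $\leq n$. For $j\in J(V)$, let $\iota_j:M\ra M\otimes J(V)$ be the map $y\mapsto y\otimes j$. Given $x\in\Psi(M)$, write $\gamma_x(j)$ for the class of $\Psi(\iota_j)x$ in the coinvariants under $U(V)\rtimes C$.

Apply Lemma \ref{scalars} to $M\otimes J(V)=M\oplus(M\otimes V)$. It shows that every class has the form $\gamma_x(1,0)$, and that $\gamma_x(c,v)=\gamma_x(c,0)$ for all $c$ and $v$. As $V$ is a non-zero free $\Lambda$-module, there are $u$ and $v$ with $u(v)=1$, and then $u\cdot(0,v)=(1,v)$. Therefore
$$
\gamma_x(1,0)=\gamma_x(1,v)=\gamma_x(0,v)=\gamma_x(0,0)=0,
$$
where the last equality holds because $\Psi$ is reduced.

The group $U(V)$ is an $R$-module on which $t\in C$ acts as the scalar $t^{-1}$. The second assertion follows from Lemma \ref{degree} and from Lemma \ref{scalars} with $W=0$.
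\end{proof}

A cone only controls homology in degree zero. Each additional cone gains one more degree.

\begin{lemma}\label{product}
Let $(D_1,J_1),\dots,(D_s,J_s)$ be $n$-cones over $\Lambda$, and let $\Psi$ be reduced of degree $\leq n$. For every finite $\Lambda$-module $M$,
$$
H_a\bigl(D_1\times\dots\times D_s;\Psi(M\otimes J_1\otimes\dots\otimes J_s)\bigr)=0\qquad\textrm{for }a<s.
$$
\end{lemma}

\begin{proof}
For $s=1$ this is the definition. For $s>1$, the functors
$$
\Psi_b(M')=H_b\bigl(D_2\times\dots\times D_s;\Psi(M'\otimes J_2\otimes\dots\otimes J_s)\bigr)
$$
are reduced of degree $\leq n$. By induction they vanish for $b<s-1$. The Lyndon--Hochschild--Serre spectral sequence has $E^2_{a,b}=H_a(D_1;\Psi_b(M\otimes J_1))$. The only term of total degree less than $s$ that remains is $E^2_{0,s-1}$, which vanishes because $(D_1,J_1)$ is an $n$-cone.
\end{proof}

We now use cones to carry out a descent step.

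\begin{lemma}\label{step}
Let $E$ be a $\pi$-finite space with fundamental group $G$, and let $A=\pi_mE$ be its first non-trivial higher homotopy group. For each prime $p$ dividing $|A|$, let $(D_p,J_p)$ be an $n$-cone over a ring $\Z/p^e$ such that $p^e$ annihilates the $p$-primary part $A_p$ of $A$. Put $D=\prod_pD_p^{\,n}$. Then there is a descent step with $G'=G\times D$ and $I$ finite, such that:
\begin{enumerate}
\item every prime dividing $|I|$ divides $|A|$;
\item if $D$ is $n$-acyclic mod a prime $\ell$, then so is the map $E''\ra E$;
\item if $H$ is a group, every map $BH\ra E$ that is injective on fundamental groups lifts to $E''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $A$ in the coinduced module $I_0=\Map(G,A)$. Every subgroup of $G$ has trivial cohomology with coefficients in $I_0$ in positive degrees. Let
$$
I=\bigoplus_pI_p,\qquad I_p=\Map(G,A_p)\otimes J_p^{\otimes n},
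$$
where $G$ acts on the first factor of $I_p$ and $D_p^{\,n}$ acts on the second. Then $I_0\subset I$, and (1) is clear. Since $E'=E\times BD$, property (3) follows from Lemma \ref{descent}(3), using the constant map to $BD$.

The fibre of $E''\ra E$ is the total space of a fibration over $BD$ with fibre $K(I,m-1)$. Its mod $\ell$ Serre spectral sequence has
$$
E^2_{a,b}=H_a\bigl(D;H_b(K(I_{\ell},m-1);\F_{\ell})\bigr),
$$
where $I_{\ell}=0$ if $\ell$ does not divide $|A|$. By hypothesis $E^2_{a,0}=0$ for $1\leq a\leq n$. Now let $1\leq b\leq n$. If $I_{\ell}=0$, the coefficients vanish. Otherwise Lemmas \ref{degree} and \ref{product} show that the normal subgroup $D_{\ell}^{\,n}$ has no homology with these coefficients in degrees less than $n$. In both cases $E^2_{a,b}=0$ for $a<n$. So all terms with $1\leq a+b\leq n$ vanish, which proves (2).
\end{proof}

This settles the problem at one prime, with groups of the same kind as $(\Z/2)^3\rtimes\Z/7$.

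\begin{proposition}\label{solvable}
Let $X$ be a simply connected $\pi$-finite space whose homotopy groups are $p$-groups. Then there is a group $G=P\rtimes(\F_q^{\times})^r$, with $P$ a finite $p$-group, such that $P_n(BG^{\wedge}_p)\simeq P_nX$.
\end{proposition}

\begin{proof}
Starting from $X$, apply Lemma \ref{step} repeatedly with the cones of Lemma \ref{cone} for $V=R$. The higher homotopy groups remain finite $p$-groups. At each stage the fundamental group has a normal Sylow $p$-subgroup whose quotient is a power of $C$. We end with a map $BG\ra X$ that is $n$-acyclic mod $p$, and $G$ has the stated form by the Schur--Zassenhaus theorem.

We have $H_1(G;\F_p)=0$, and $X$ is $p$-complete. So the map extends to a map of simply connected spaces $BG^{\wedge}_p\ra X$, which is again $n$-acyclic mod $p$. The homotopy groups of its fibre are finite $p$-groups, so the first non-trivial one is visible in mod $p$ homology. Hence the fibre is $n$-connected.
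\end{proof}

\section{Highly acyclic finite groups}

To work integrally, we must remove mod $p$ homology without creating homology at other primes. We will therefore extend only by $p$-groups. This is possible if the copies of $\F_q^{\times}$ that the cones require are already present in the centre of the group.

We first record how such central subgroups persist.

\begin{lemma}\label{central}
Let $\widehat{G}\ra G$ be an epimorphism of finite groups whose kernel $A$ is an abelian $p$-group. Let $T$ be a central subgroup of $G$, of order prime to $p$, that acts trivially on $A$. Then $T$ is the isomorphic image of a central subgroup of $\widehat{G}$.
\end{lemma}

\begin{proof}
The preimage of $T$ is a central extension of $T$ by $A$. By coprimality it is $A\times\widehat{T}$ for a unique subgroup $\widehat{T}\cong T$. By uniqueness $\widehat{T}$ is normal in $\widehat{G}$, so $[\widehat{T},\widehat{G}]\subset\widehat{T}\cap A=1$.
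\end{proof}

\begin{proposition}\label{kill}
Let $q=q(p,n)$ and $C=\F_q^{\times}$. Let $Q$ be a finite group with $H_1(Q;\F_p)=0$ whose centre contains a subgroup isomorphic to $C^{n^3}$. Then there is an epimorphism $G\ra Q$, whose kernel is a finite $p$-group, such that $G$ is $n$-acyclic mod $p$.
\end{proposition}

\begin{proof}
Say that a connected space $E$ is \emph{$r$-admissible} if:
\begin{enumerate}
\item[(a)] $\pi_1E$ maps onto $Q$ with kernel a finite $p$-group, and the higher homotopy groups of $E$ are finite $p$-groups;
\item[(b)] $E$ is $n$-acyclic mod $p$;
\item[(c)] $\pi_1E$ has a central subgroup $T\cong C^r$ that acts trivially on the higher homotopy groups of $E$.
\end{enumerate}

The fibre of $BQ\ra BQ^{\wedge}_p$, a mod $p$ version of Dror's acyclic fibre \cite{Dror}, is $n^3$-admissible. Indeed, it is mod $p$ acyclic, and its fundamental group is a central extension of $Q$ by $\pi_2BQ^{\wedge}_p$. Its higher homotopy groups are $\pi_{i+1}BQ^{\wedge}_p$, with trivial action of the fundamental group. Thus (c) follows from Lemma \ref{central}.

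We claim that if $E$ is $r$-admissible with $r\geq n$, then there is a descent step, applied to the first non-trivial higher homotopy group of $E$, for which $E''$ is $(r-n)$-admissible. Granting this, at most $n(n-1)/2$ steps produce a space $E$ satisfying (a) and (b) with $\pi_iE=0$ for $2\leq i\leq n$. For $G=\pi_1E$, the map $E\ra BG$ is then a homology isomorphism in degrees $\leq n$, and the proposition follows.

\smallskip
\emph{Construction of the step.} Write $G=\pi_1E$ and $T=C_1\times\dots\times C_r$, with each $C_i$ a copy of $C$. Let $A=\pi_mE$ be the first non-trivial higher homotopy group, and choose $e$ with $p^eA=0$. Let $\Lambda$ and $R$ be as in Section 3.

Since $T$ acts trivially on $A$, we can embed $A$ in the $G$-module $I_0=\Map(G/T,A)$ by $a\mapsto(gT\mapsto g^{-1}a)$. The group $T$ acts trivially on $I_0$. By Shapiro's lemma, $H^{m+1}(G;I_0)=H^{m+1}(T;A)=0$.

For $1\leq i\leq n$, let $T$ act on $R$ through its projection to $C_i$, and let $V_i$ be the induced $RG$-module. It is free over $R$. Since $T$ is central, $C_i$ acts on $V_i$ by scalars, and $C_j$ acts trivially for $j\neq i$. Put
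$$
U=\prod_{i=1}^nU(V_i),\qquad G'=U\rtimes G,\qquad I=I_0\otimes J(V_1)\otimes\dots\otimes J(V_n).
$$
Here $G'$ acts on $I_0$ through $G$, on $J(V_i)$ through $U(V_i)\rtimes G$, and diagonally on $I$. Then $I_0\subset I$, and Lemma \ref{descent} gives maps $E''\ra E'\ra E$.

Condition (a) for $E''$ holds because $U$ and $I$ are finite $p$-groups. The subgroup $C_{n+1}\times\dots\times C_r$ acts trivially on $U$, so it is central in $G'$. It also acts trivially on $I$. This gives (c) for $E''$, using Lemma \ref{central} when $m=2$.

\smallskip
\emph{Verification of} (b). The covering space of $E$ with fundamental group $T$ is nilpotent by (c). Hence $T$ acts nilpotently on $H_*(\widetilde{E};\F_p)$ \cite[Chapter II, \S2]{HMR}. As its order is prime to $p$, it acts trivially.

The fibre of $E'\ra E$ is $BU$. By Lemma \ref{cone} and the K\"unneth formula, $H_b(U;\F_p)_T=0$ for $1\leq b\leq n$, so $T$ has no homology at all with these coefficients. Lemma \ref{vanishing} gives $H_a(E;H_b(U;\F_p))=0$ for $a<n$ and $1\leq b\leq n$. Since $E$ is $n$-acyclic mod $p$, the Serre spectral sequence shows that $E'$ is too.

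Next consider the subgroup
$$
D=U\rtimes(C_1\times\dots\times C_n)=\prod_{i=1}^n\bigl(U(V_i)\rtimes C_i\bigr).
$$
It is normal in $G'$ and its image in $G$ lies in $T$. So it acts trivially on $I_0$, and on the mod $p$ homology of $\widetilde{E'}=\widetilde{E}$. Its $i$-th factor acts only on the factor $J(V_i)$ of $I$. For $1\leq b\leq n$, let $\mathcal{H}_b=H_b(K(I,m-1);\F_p)$. Lemmas \ref{degree}, \ref{cone} and \ref{product} give $H_a(D;\mathcal{H}_b)=0$ for $a<n$. By Lemma \ref{vanishing}, $H_a(E';\mathcal{H}_b)=0$ for $a<n$. The Serre spectral sequence of $E''\ra E'$ now shows that $E''$ is $n$-acyclic mod $p$.
\end{proof}

It remains to find one perfect group that satisfies the hypothesis of Proposition \ref{kill} at every prime dividing its order.

\begin{lemma}\label{heisenberg}
For each $t\geq2$ there is a finite perfect group $S_t$ with a central cyclic subgroup of order $t$, such that every prime dividing $|S_t|$ divides $30t$.
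\end{lemma}

\begin{proof}
Let $W\subset(\Z/t)^5$ consist of the vectors with coordinate sum zero, and let $\langle\ ,\ \rangle$ be the dot product. Give $W\times W\times\Z/t$ the product
$$
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+\langle a,b'\rangle).
$$
The alternating group $A_5$ acts on this group by permuting coordinates in both copies of $W$. Let $S_t$ be the semidirect product. The subgroup $\Z/t$ is central.

The vectors $e_j-e_i$ generate $W$. If $l\neq i,j$ and $g\in A_5$ fixes $l$ and sends $i$ to $j$, then $e_j-e_i=(g-1)(e_i-e_l)$. So both copies of $W$ lie in the commutator subgroup of $S_t$. So does $\Z/t$, because $\langle e_1-e_2,e_1-e_3\rangle=1$. Since $A_5$ is perfect, so is $S_t$.
\end{proof}

\begin{theorem}\label{quotient}
For every $n\geq1$, every finite perfect group $Q_0$ is a quotient of an $n$-acyclic finite group.
\end{theorem}

\begin{proof}
Write $q_p=q(p,n)$. Choose an integer $\nu$ that exceeds every prime divisor of $30|Q_0|$, and every prime divisor of $q_p-1$ for the finitely many primes $p\leq n+1$. Consider the perfect group
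$$
Q=Q_0\times\prod_{p\leq\nu}(S_{q_p-1})^{n^3}.
$$
For $p>n+1$ we have $q_p=p$, so the prime divisors of $q_p-1$ are smaller than $p$. It follows that every prime dividing $|Q|$ is at most $\nu$.

For each prime $p\leq\nu$, the centre of $Q$ contains $(\F_{q_p}^{\times})^{n^3}$. Proposition \ref{kill} gives an epimorphism $G_p\ra Q$ whose kernel is a $p$-group, with $G_p$ $n$-acyclic mod $p$. Let $G$ be the fibre product over $Q$ of the groups $G_p$, for $p\leq\nu$. It is finite and maps onto $Q_0$.

If $p\leq\nu$, the projection $G\ra G_p$ is onto and its kernel has order prime to $p$. Thus $H_*(G;\F_p)=H_*(G_p;\F_p)$. If $p>\nu$, then $p$ does not divide $|G|$. So $G$ is $n$-acyclic mod $p$ for every prime $p$, and hence $n$-acyclic.
\end{proof}

\section{Plus constructions of classifying spaces}

We can now make the cones integrally acyclic in a range.

\begin{lemma}\label{integralcone}
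For all $n$, $p$ and $e$, there is an $n$-cone $(D,J)$ over $\Z/p^e$ in which $D$ is $n$-acyclic.
\end{lemma}

\begin{proof}
Let $q=q(p,n)$, and regard $C=\F_q^{\times}$ as a central subgroup of $S=S_{q-1}$. Let $V$ be the $RS$-module induced from the $C$-module $R$, so that $C$ acts on $V$ by scalars. The group $D_0=U(V)\rtimes S$ contains $U(V)\rtimes C$. Hence $(D_0,J(V))$ is an $n$-cone, by Lemma \ref{cone}.

The same lemma shows that the $p$-group $U(V)_C$ is trivial modulo $p$, hence trivial. So $D_0$ is perfect. By Theorem \ref{quotient} it is a quotient of an $n$-acyclic finite group $D$. Letting $D$ act on $J(V)$ through $D_0$ does not change any coinvariants.
\end{proof}

We prove the main theorem in a relative form, which will allow us to pass to the limit.

\begin{theorem}\label{main}
Let $X$ be a $\pi$-finite space, $H$ a finite group, and $\varphi:BH\ra X$ a map. For every $n\geq1$ there are a finite group $G$ containing $H$ and an $n$-acyclic map $BG\ra X$ whose restriction to $BH$ is homotopic to $\varphi$. In particular, every finite group embeds in an $n$-acyclic finite group.
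\end{theorem}

\begin{proof}
\emph{Step 1.} Suppose that $\varphi$ is injective on fundamental groups. This includes the case $H=1$. Starting from $X$, apply Lemma \ref{step} repeatedly with the cones of Lemma \ref{integralcone}. Each map $E''\ra E$ so obtained is a map of $\pi$-finite spaces that is $n$-acyclic mod every prime, hence $n$-acyclic. At each step the map from $BH$ lifts, and the lift is again injective on fundamental groups. After finitely many steps we reach an aspherical $\pi$-finite space, which is the required $BG$.

\smallskip
\emph{Step 2.} We embed an arbitrary finite group $H$ in an $n$-acyclic finite group. The space $BGL(\F_2)^+$ is an infinite loop space under block sum, and its homotopy groups are finite \cite{Quillen}. The pointed homotopy classes of maps $BH\ra P_{n+1}BGL(\F_2)^+$ therefore form a finite group. So a suitable multiple of the regular representation of $H$ over $\F_2$ defines the trivial class.

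Since $BH$ has finite skeleta, there is then an embedding $H\subset L=GL_d(\F_2)$, with $d\geq3$, for which the composite
$$
BH\longrightarrow BL\longrightarrow P_{n+1}BL^+
$$
is null-homotopic. Let $E$ be the fibre of the second map. The target is simply connected and $\pi$-finite, and the map is a homology isomorphism in degrees $\leq n+1$. Hence $E$ is $\pi$-finite and $n$-acyclic. The map $BH\ra BL$ lifts to $E$, and the lift is injective on fundamental groups. Step 1 gives a finite group $\Gamma\supset H$ and an $n$-acyclic map $B\Gamma\ra E$. It follows that $\Gamma$ is $n$-acyclic.

\smallskip
\emph{Step 3.} For arbitrary $\varphi$, take $\Gamma\supset H$ as in Step 2. The map $BH\ra X\times B\Gamma$ given by $\varphi$ and the inclusion is injective on fundamental groups. Apply Step 1 to it, and compose with the projection $X\times B\Gamma\ra X$, which is $n$-acyclic.
\end{proof}

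For a perfect normal subgroup $N$ of $G$, write $BG^+_N$ for the plus construction with respect to $N$.

\begin{corollary}\label{sections}
Let $n\geq1$.
\begin{enumerate}
\item Let $X$ be a connected space. There is a finite group $G$ with a perfect normal subgroup $N$ such that $P_nX\simeq P_n(BG^+_N)$ if and only if $\pi_1X,\dots,\pi_nX$ are finite.
\item For any finite abelian groups $A_2,\dots,A_n$ there is a finite perfect group $G$ with $H_i(G;\Z)\cong A_i$ for $2\leq i\leq n$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $G$ is finite, the universal cover $BN^+$ of $BG^+_N$ has finite reduced homology groups, and hence finite homotopy groups. This proves that the condition in (1) is necessary.

Conversely, take an $n$-acyclic map $BG\ra P_nX$ with $G$ finite. It is onto on fundamental groups. Its kernel $N$ is a quotient of the fundamental group of the fibre, and is therefore perfect. The induced map $BG^+_N\ra P_nX$ is an isomorphism on fundamental groups. On the homology of universal covers it is an isomorphism in degrees $\leq n$ and an epimorphism in degree $n+1$. By the Whitehead theorem it is an isomorphism on $\pi_i$ for $i\leq n$.

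For (2), apply Theorem \ref{main} to the $(n+1)$-st Postnikov section of the wedge of the Moore spaces $M(A_i,i)$.
\end{proof}

The same freedom passes to the functors mentioned in the introduction. For example, a finite perfect group $G$ has no non-trivial quotient of odd order, by the Feit--Thompson theorem. The $B\Z/2$-nullification of $BG$ is then $\prod_{p\neq2}BG^{\wedge}_p$ \cite{Flores07a}. By Corollary \ref{sections}, its $n$-th Postnikov section can be any simply connected $n$-type whose homotopy groups are finite of odd order.

Finally we let $n$ tend to infinity.

\begin{corollary}\label{locfin}
Every $\pi$-finite space $X$ is homotopy equivalent to $BG^+_N$ for some countable locally finite group $G$ and some perfect normal subgroup $N$.
\end{corollary}

\begin{proof}
Repeated use of Theorem \ref{main} gives finite groups $G_1\subset G_2\subset\cdots$ and $n$-acyclic maps $f_n:BG_n\ra X$ such that $f_{n+1}$ restricts to $f_n$ up to homotopy. Let $G$ be the union of the groups $G_n$. The mapping telescope of the spaces $BG_n$ is a model for $BG$, and the maps and homotopies define a map $f:BG\ra X$. The fibre of $f$ is the telescope of the fibres of the maps $f_n$, so it is acyclic. Hence $f$ is the plus construction with respect to the kernel of $\pi_1f$.
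\end{proof}

\end{document}
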